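\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exercise}[theorem]{Exercise}

\def\rr{\mathbb R}\def\zz{\mathbb Z}\def\qq{\mathbb Q}
\def\gg{\mathfrak g}\def\hg{\mathfrak h}\def\kg{\mathfrak k}
\def\og{\mathfrak o}\def\wg{\mathfrak w}\def\zg{\mathfrak z}
\def\Cc{\mathcal C}\def\Fc{\mathcal F}\def\Gc{\mathcal G}
\def\Lc{\mathcal L}\def\Nc{\mathcal N}\def\Tc{\mathcal T}
\def\e{\mathsf e}\def\eps{\varepsilon}\def\om{\omega}\def\d{\partial}
\def\ch{\mathrm{ch}}\def\Diff{\mathrm{Diff}}
\def\BG{B\overline G}\def\BGa{B\overline\Gamma}
\newcommand{\cqfd}{\hfill\rule{1ex}{1ex}\medskip}

\begin{document}

\begin{center}
{\large\bf SECONDARY CHARACTERISTIC CLASSES, SCHWINGER TERMS,\\[1mm]
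AND THE GODBILLON--VEY CONJECTURE}
\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that in degree two the secondary characteristic classes of diffeomorphism and gauge symmetry, taken together, are complete invariants. In particular the Godbillon--Vey class is an isomorphism $\pi_3(\BGa_1)\to\rr$, and the discrete group of orientation preserving smooth diffeomorphisms of the circle has second homology $\zz\oplus\rr$. For $n\ge2$ the Haefliger space $\BGa_n$ is $(n+2)$-connected, which proves the Haefliger--Thurston conjecture in codimension two. The method is to replace a cycle with vanishing classes by a rapidly decreasing sequence of homologous cycles, and to sum that sequence inside the group.
\end{abstract}

\section{Introduction}

This paper is about the completeness of secondary characteristic classes. In \cite{P}, Perrot extends the characteristic maps of Connes and Moscovici \cite{CM} to Hopf algebras acting on spectral triples. For the gauge group of a principal bundle his secondary classes are the Lie algebra cocycles of the BRS descent, the Schwinger term being the one of degree two. He shows that they are detected by algebraic $K$-theory, which is built from the cycles of a discrete group. We ask the converse question. If all such cocycles vanish on a cycle of the symmetry group made discrete, is the cycle a boundary?

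For gauge transformations alone the answer is no, since evaluation at a point sees the large group $H_2(SU(2)^\delta)$ \cite{Sa}. For diffeomorphisms, the symmetry behind the Hopf algebras of \cite{CM}, the cocycles are those of Gelfand--Fuks, and the question goes back to the work of Haefliger, Mather and Thurston in the early seventies. We answer it in degree two. Let $K$ be a compact connected semisimple Lie group with $s\ge0$ simple factors, $G$ the group of compactly supported smooth automorphisms of the principal bundle $\rr^n\times K$, and $\BG$ the homotopy fibre of $BG^\delta\to BG$. We show that integration of the Lie algebra cocycles gives an isomorphism
\begin{equation}\label{main}
\ch:\ H_2(\BG)\ \stackrel{\sim}{\longrightarrow}\
\begin{cases}\rr^{1+s}& n=1,\\ 0& n\ge2.\end{cases}
\end{equation}
The main case is $K=1$, that is, $G=\Diff_c(\rr^n)$. Let $\BGa_n$ be the classifying space of smooth Haefliger structures of codimension $n$ with trivialized normal bundle. Then (\ref{main}) says that
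\begin{equation}\label{main2}
\mathrm{gv}:\ \pi_3(\BGa_1)\stackrel{\sim}{\longrightarrow}\rr\ ,\qquad\quad \pi_{n+2}(\BGa_n)=0\quad(n\ge2).
\end{equation}
The first statement is the conjecture of our title. Thurston proved that gv is onto \cite{T1}. Towards injectivity, Tsuboi treated the cycles carried by tori \cite{Ts1}, and characterized the kernel up to limits in a class of less regular foliations \cite{Ts3}. Haefliger showed that $\BGa_n$ is $n$-connected \cite{Hae}, and Mather and Thurston that it is $(n+1)$-connected \cite{M1,T2}. The Haefliger--Thurston conjecture predicts that it is $2n$-connected. In class $C^1$ the space is contractible \cite{Ts2}, but to our knowledge the bound $n+1$ had not been improved in the smooth case; see \cite{Me,N}. The second statement of (\ref{main2}) proves the conjecture for $n=2$. For $n\ge3$ it gives the first open degree, and we do not treat the degrees $n+3,\ldots,2n$.\\

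The plan is as follows. Section \ref{schar} defines the characteristic map and collects some standard estimates.

In section \ref{scom} we write an element close to the identity as a product of three commutators of elements close to the identity, with no loss of derivatives. This sharpens the perfectness theorems of \cite{T2,M2,E,Se,HRT}. We use Mather's dilation \cite{M2} and the commutator trick of Burago, Ivanov and Polterovich \cite{BIP}. The idea of placing a rapidly decreasing sequence of diffeomorphisms on disjoint balls comes from \cite{CF,A}.

Section \ref{ssum} contains a summation principle: a cycle is a boundary if it is homologous, in a uniform way, to a rapidly decreasing sequence of cycles. It is a smooth substitute for the infinite repetition arguments available in low regularity.

Section \ref{slie} is algebraic. We determine the Schwinger terms of the Lie algebra of $G$ assuming neither continuity nor $\rr$-linearity. For continuous cocycles this is classical \cite{F,PS}.

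In section \ref{sren} we apply this to the graded Lie ring of a filtered central extension. The outcome is a renormalization map, which replaces a small cycle in the kernel of $\ch$ by a much smaller one. A Nash--Moser iteration and the summation principle then give (\ref{main}). Section \ref{sfol} draws the consequences for foliations and central extensions.\\

Everything is of class $C^\infty$, and homology has integer coefficients. We write ${}^gf=gfg^{-1}$ and $[f,g]=fgf^{-1}g^{-1}$. The ball of radius $\rho$ about the origin is $B_\rho$. Constants $C,C_r,\ldots$ may change from line to line.

\section{The characteristic map}\label{schar}

We first fix coordinates on $G$. Its elements are the maps $(x,k)\mapsto(\bar f(x),\phi(x)k)$, and supports are understood in the base $\rr^n$. Its Lie algebra is $\gg=C_c^\infty(\rr^n,\rr^n\oplus\kg)$, with the bracket of vector fields on $\rr^n\times K$. For $X=(\xi,\psi)\in\gg$, with $C^r$-norm $\|X\|_r$, put
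$$\e(X)(x,k)=(x+\xi(x),e^{\psi(x)}k)\ ,\qquad |\e(X)|_r=\|X\|_r\ .$$
This is a chart at the identity. We call $f$ {\it small} if $|f|_1$ is below a suitable fixed constant.

For small $f$ one has $\|Y\circ\bar f\|_r\le C_r(\|Y\|_r+\|Y\|_1|f|_r)$ and $|f^{-1}|_r\le C_r|f|_r$ \cite{Ham}. Hence $|fg|_r\le(1+C_r|f|_1)|g|_r+C_r|f|_r$. By induction, if $\sum|f_i|_1$ is small enough,
\begin{equation}\label{prod}
|f_1^{\pm1}\cdots f_m^{\pm1}|_r\le C_r\sum|f_i|_r\ ,\qquad C_r\ \mbox{independent of}\ m.
\end{equation}
Let $x=\|X\|_{r+3}$ and $y=\|Y\|_{r+3}$. For small elements Taylor's formula gives
\begin{equation}\label{tay}
\begin{aligned}
\e(X)\e(Y)&=\e(X+Y+R)\ , & \|R\|_r&\le Cxy\ ,\\
[\e(X),\e(Y)]&=\e(-[X,Y]+R')\ , & \|R'\|_r&\le Cxy(x+y)\ ,
\end{aligned}
\end{equation}
where $C$ is a polynomial in $x,y$ depending on $r$. The mean value formula gives
\begin{equation}\label{conj}
|[\e(\tau V),f]|_r\le C_r\tau|f|_{r+1}\ ,\qquad |{}^gf|_r\le C|f|_r\ .
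\end{equation}
In the first inequality $V$ is fixed, and $\tau$ and $|f|_2$ are small. In the second $f$ is small, and $C$ is polynomial in the derivatives of order $\le r+1$ of $g$ on a ball supporting $f$, and of $g^{-1}$ on its image. Convolution followed by a cut-off gives smoothing operators $M_\Lambda$, $\Lambda\ge1$, from fields supported in $B_1$ to fields supported in $B_2$, with
\begin{equation}\label{smo}
\|M_\Lambda X\|_{r+l}\le C_{r,l}\Lambda^l\|X\|_r\ ,\qquad \|X-M_\Lambda X\|_r\le C_{r,l}\Lambda^{-l}\|X\|_{r+l}\ .
\end{equation}
Let $E=\sum x_i\d_i$. Put $\nu=n+1$ on the vector part of $\gg$ and $\nu=n$ on the gauge part. Then $\nu Y=\sum_i[\d_i,x_iY]-[E,Y]$. Cutting off $E$ and the $\d_i$ outside a neighbourhood of the support of $Y$, we obtain
\begin{equation}\label{perf}
Y=\sum_{i=0}^n[V_i,Y_i]\ ,
\end{equation}
where the $V_i$ depend only on the cut-off, and the components of $Y_i$ are those of $Y$ times fixed polynomials.\\

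The space $\BG$ is the smooth singular complex of $G$ divided by right translations. Conjugation by $g$ acts on it as left translation by $g$, so it is homotopic to the identity when $g$ is isotopic to the identity. Let $D$ be the group generated by the translations of $\rr^n$ and by $x\mapsto2x$. Since isotopies can be cut off, $D$ acts trivially on $H_*(\BG)$.

Embed $K$ in a unitary group, and let $\Pi$ be the nearest point projection from matrices onto $K$, extended by the identity of $\rr^n$. If all the $f_if_j^{-1}$ are small, then $(t_i)\mapsto\Pi\circ\sum t_if_i$ is a {\it straight simplex} of $G$ with vertices $f_0,\ldots,f_p$. This construction commutes with faces, with right translations and with $D$. So a chain of the bar complex of $G$ with small enough entries defines a chain of $\BG$. Conversely, by subdivision and linear homotopy, every class in $H_2(\BG)$ is represented by a bar cycle whose entries have arbitrarily small $C^r$-norm, for any given $r$. Using $D$, we may take them supported in $B_1$.

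A {\it relator} of genus $g$ is a tuple $z=(a_1,b_1,\ldots,a_g,b_g)$ with $\prod[a_i,b_i]=1$. Let $|z|_r$ be the largest norm of an entry. Fix a bar cycle representing the fundamental class of the surface group. If $|z|_1$ is small enough in terms of $g$, its image defines $[z]\in H_2(\BG)$. For small enough relators, concatenation and inversion correspond to sum and opposite.

Put $\zg=0$ if $n\ge2$, and $\zg=\rr^{1+s}$ if $n=1$. In the latter case consider the Gelfand--Fuks and Kac--Moody cocycles
$$c\big((\xi,\psi),(\eta,\varphi)\big)=\Big(\int\xi'''\eta\ ,\ \int\langle\psi',\varphi\rangle_1\ ,\ldots,\ \int\langle\psi',\varphi\rangle_s\Big)\in\zg\ ,$$
where $\langle\ ,\ \rangle_i$ is the Killing form of the $i$-th simple factor. For $n\ge2$ put $c=0$. The cocycle $c$ defines a closed right invariant two-form on $G$, whose integral is the {\it characteristic map}
$$\ch:H_2(\BG)\to\zg\ .$$
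Its integral over straight triangles is a group cocycle $\beta(f,g)$, defined for small $f,g$. Up to a fixed sign, $\ch[z]$ is the central coordinate of $\prod[a_i,b_i]$ computed in the local extension defined by $\beta$. Now $\beta$ is the integral over $\rr$ of a smooth function of the $3$-jets of the vertices, and it vanishes when $f=1$ or $g=1$. Thus, for elements with fixed support and bounded $C^4$-norm, the central coordinate of a given word is Lipschitz in the $C^4$-norm. Moreover $\beta(\e(X),\e(Y))=O(xy)$, and the central coordinate of $[\e(X),\e(Y)]$ is
\begin{equation}\label{cent}
\pm c(X,Y)+O(xy(x+y))\ ,\qquad x=\|X\|_4\ ,\ y=\|Y\|_4\ .
\end{equation}

\section{Commutators without loss of derivatives}\label{scom}

From now on $q=n+3$. The important feature of the next statement is that the same index $r$ occurs on both sides of the estimate.

\begin{proposition}\label{pcom}
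There are a ball $B'$ and constants $\sigma_0,C_r>0$ with the following property. If $0<\sigma\le\sigma_0$ and $f\in G$ is supported in $B_1$ with $|f|_q\le\sigma^4$, then $f=[a_1,b_1][a_2,b_2][a_3,b_3]$, where the $a_i,b_i$ are supported in $B'$ and
$$|a_i|_r+|b_i|_r\le C_r(\sigma+\sigma^{-3}|f|_r)\ ,\qquad r\ge q\ .$$
For fixed $\sigma$ they depend continuously on $f$.
\end{proposition}
By scaling, the same holds with any fixed ball in place of $B_1$.\\

\noindent{\it Proof:} Let $u,h\in G$, and put $h'={}^{u^m}h$ and $F={}^{u^{m-1}}h\cdots{}^uh\cdot h$. Then ${}^uF\cdot h=h'F$, which reads
\begin{equation}\label{roll}
h=[u,F^{-1}]\,[F^{-1},h']\,h'\ .
\end{equation}

i) {\it One step.} Let $A$ be large, $\tau\le A^{-2q}$ and $|f|_q\le\tau^2$. We claim that
\begin{equation}\label{step}
f=\prod_{l=1}^{L}[a_l,b_l]\cdot f'\ ,\qquad L\le CA^n\ ,
\end{equation}
with $f'$ supported in $B_1$, the $a_l,b_l$ supported in a fixed ball $B$, and for $r\ge q$
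$$|f'|_r\le C_rA^{-1}|f|_r\ ,\qquad |a_l|_r+|b_l|_r\le C_r(\tau+A^r\tau^{-1}|f|_r)\ .$$
Let $f=\e(X)$, and write $M_AX=\sum[V_i,Y_i]$ by (\ref{perf}). Put
$$p=\prod_i[\e(\tau V_i),\e(-Y_i/\tau)]\ ,\qquad h=p^{-1}f\ .$$
As $\|Y_i/\tau\|_3\le C|f|_q/\tau\le C\tau$, the estimates (\ref{prod})--(\ref{smo}) give
$$|h|_0\le C(A^{-q}+\tau)|f|_q\ ,\qquad |h|_r\le C_rA|f|_r\ .$$
Let $\e(H)$ be the conjugate of $h$ by $x\mapsto Ax$. Then $\|H\|_0\le CA^{1-q}|f|_q$, and the derivatives of $H$ of order $r$ are at most $C_rA^{2-r}|f|_r$. By interpolation $\|H\|_r\le C_rA^{2-q}|f|_r$.

Take a partition of unity $\chi_1,\ldots,\chi_N$ on the support of $H$, subordinate to balls of radius one, with $N\le CA^n$ and derivatives bounded independently of $A$. Then $\e(H)$ is the product of the elements $\e(\sum_{j<i}\chi_jH)^{-1}\e(\sum_{j\le i}\chi_jH)$, each supported in one of the balls. Let $h'_i$ be the $i$-th of them, translated into $B_1$. Thus $h=h_1\cdots h_N$, where $h_i'$ is the conjugate of $h_i$ by a homothety $g_i$ of ratio $A$ and bounded centre, and $|h_i'|_r\le C_rA^{2-q}|f|_r$. By (\ref{prod}), the element $f'=h'_1\cdots h'_N$ satisfies $|f'|_r\le C_rA^{n+2-q}|f|_r$, as required.

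Let $m=\lceil A/\tau\rceil$. Let $u_i$ be the homothety $g_i^{1/m}$, cut off outside a large fixed ball, so that $|u_i|_r\le C_r\tau$. For $0\le j\le m$, the conjugate of $h_i$ by $u_i^j$ is a copy of $h_i'$ shrunk by a factor between $1$ and $A$. Its $C^1$-norm is at most $|h_i'|_1\le CA^{-2}\tau^2$, and its $C^r$-norm is at most $A^r|h_i'|_r$. So (\ref{prod}) applies to the element $F_i$ of (\ref{roll}), and $|F_i|_r\le C_rA^r\tau^{-1}|f|_r$. Substitute (\ref{roll}) for each $h_i$ in $f=ph_1\cdots h_N$, and move the $h'_i$ to the right. This conjugates the commutators by the products $h_1'\cdots h'_{i-1}$, which preserves the bounds by (\ref{prod}). The claim follows.

ii) {\it Iteration.} Fix $A_0\ge4C_q$ large. Apply (\ref{step}) repeatedly, starting from $f_0=f$, with $A_k=A_0+k$ and $\tau_k=2^{-k}\sigma^2$. For small $\sigma$ the conditions $\tau_k\le A_k^{-2q}$ and $|f_k|_q\le\tau_k^2$ hold for every $k$, and $|f_k|_r\le C_r^k|f|_r/k!$. The $k$-th step produces $O((k+1)^n)$ commutators, with entries of norm at most $C_r2^{-k}(\sigma^2+\sigma^{-2}|f|_r)$. Number all the commutators consecutively, and define $p_l$ by $p_1=f$ and $p_l=[a_l,b_l]p_{l+1}$. Since $f_k\to1$, (\ref{prod}) gives for every $m$
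\begin{equation}\label{rapid}
|a_l|_r+|b_l|_r+|p_l|_r\le C_{r,m}\,l^{-m}(\sigma^2+\sigma^{-2}|f|_r)\ .
\end{equation}

iii) {\it Three commutators.} There is a compactly supported flow $T^t$ such that the balls $T^lB$, $l\ge0$, are disjoint, and the derivatives of $T^l$ on $B$ and of $T^{-l}$ on $T^lB$ grow polynomially in $l$. To see this, take a fast translation flow, which extends smoothly to the sphere $S^n$. Remove a point away from the tube swept out by $B$, and cut off the flow near that point. Then identify the complement with $\rr^n$ by a diffeomorphism equal to the identity on $B$. Write $T=T^1$. By (\ref{conj}) and (\ref{rapid}), the products
$$a=\prod_{l\ge1}{}^{T^l}a_l\ ,\qquad b=\prod_{l\ge1}{}^{T^l}b_l\ ,\qquad P=\prod_{l\ge1}{}^{T^l}p_l$$
converge in $G$, with norms at most $C_r(\sigma^2+\sigma^{-2}|f|_r)$. Looking at each ball, we find
$$f=[a,b]\cdot{}^{T^{-1}}P\cdot P^{-1}\ .$$
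Apply (\ref{roll}) with $h={}^{T^{-1}}P$, $m=\lceil1/\sigma\rceil$ and $u=T^{1/m}$. It writes ${}^{T^{-1}}P\cdot P^{-1}$ as a product of two commutators. Since $m|P|_1\le C\sigma$, (\ref{prod}) gives the stated bounds. Each step is continuous in $f$, and the infinite products converge uniformly on bounded sets, whence the continuity. \cqfd

\section{Summation of cycles}\label{ssum}

We now add up infinitely many cycles by placing them along a ray going to infinity. Let $\Nc$ be the group of sequences $(f_j)$ in $G$, supported in a common compact set, with $|f_j|_r=O(2^{-mj})$ for all $r$ and $m$. Two sequences are identified when they agree for large $j$. The group $D$ acts on $\Nc$, and so does the shift $f^+_j=f_{j+1}$.

The group $\Nc$ is perfect. Indeed, by a diagonal choice there are $\sigma_j>0$, decreasing faster than every exponential, such that for each $r$ one has $|f_j|_r\le\sigma_j^4$ for large $j$. Then proposition \ref{pcom} applies.

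\begin{proposition}\label{psum}
Let $z=(z_j)$ be a two-cycle of the bar complex of $\Nc$. If $z$ and $z^+$ have the same class in the coinvariants $H_2(\Nc)_D$, then $[z_j]=0$ in $H_2(\BG)$ for all large $j$.
\end{proposition}
{\it Proof:} By hypothesis there is a finite identity
\begin{equation}\label{wit}
z-z^+=\d w+\sum_\alpha({}^{h_\alpha}y_\alpha-y_\alpha)\ ,
\end{equation}
where the $y_\alpha$ are cycles and each $h_\alpha$ is a translation or the doubling map. Let $y$ denote any of the cycles $z$, $z^+$, $y_\alpha$, ${}^{h_\alpha}y_\alpha$. Since $\Nc$ is perfect, the K\"unneth formula shows that the diagonal image of $y$ in $\Nc\times\Nc$ is homologous to $(y,1)+(1,y)$. Choose chains realizing these homologies. Only finitely many sequences occur in these chains and in (\ref{wit}). Let $j_0$ be so large that for $j\ge j_0$ they are all small and all the identities hold. Let $T$ be a translation which moves a ball containing all their supports off itself.

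Let $\phi$ be a map from a set of positive integers to $\{j\ge j_0\}$, such that $k\le2^{\phi(k)+1}$. For a sequence $f$ supported in that ball, put
$$\Sigma_\phi(f)=\prod_k{}^{T^k}f_{\phi(k)}\ .$$
This differs from the identity by a field of Schwartz class, so it extends smoothly to $S^n$. All the supports stay within bounded distance of a ray. Choose a point $o$ far from that ray, and let $G'\cong G$ be the group of compactly supported automorphisms over $S^n\setminus\{o\}$. The map $\Sigma_\phi$ is multiplicative and takes our entries to small elements. Using straight simplices in the original coordinates, we get classes $[\Sigma_\phi y]\in H_2(B\overline{G'})$, with two properties.

First, $[\Sigma_\phi y]$ is additive when the domain of $\phi$ is split into two parts. This follows by pushing forward the chosen chains of $\Nc\times\Nc$. Second, $[\Sigma_\phi y]$ is unchanged under conjugation by $T$ or by an $h_\alpha$. Indeed these maps belong to smooth flows on $S^n$, which can be cut off near $o$.

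Let $\phi(k)=j$ for $2^j\le k<2^{j+1}$, and $\phi'(k)=j$ for $2^j<k\le2^{j+1}$. The two sums are conjugate by $T$, and $\phi=\phi'$ away from the powers of two. Cancelling the common part, we obtain
$$\Phi(y):=[\Sigma_{2^j\mapsto j}\,y]=[\Sigma_{2^{j+1}\mapsto j}\,y]\ .$$
The doubling map $h$ conjugates $\Sigma_{2^j\mapsto j}\,y$ to $\Sigma_{2^{j+1}\mapsto j}\,{}^hy$, and translations commute with $T$. Hence $\Phi({}^{h_\alpha}y_\alpha)=\Phi(y_\alpha)$ for all $\alpha$, and (\ref{wit}) gives $\Phi(z)=\Phi(z^+)$. On the other hand, the second expression for $\Phi(z^+)$ is the first expression for $\Phi(z)$ with the term $j_0$ removed. Therefore $[z_{j_0}]=0$ in $H_2(B\overline{G'})$. Finally, identify $S^n\setminus\{o\}$ with $\rr^n$ by a diffeomorphism equal to the identity on a ball supporting this term. \cqfd

\section{Schwinger terms without continuity}\label{slie}

In this section we compute the biadditive two-cocycles of $\gg$ with values in an arbitrary abelian group $Q$. We need the result with parameters. Let $\og$ be a unital algebra of germs of real functions along a filter on a set. Let $\Cc$ be an $\og$-algebra of germs of $C_c^\infty(\rr^n)$-valued functions, each of which is supported in a fixed compact subset of $\rr^n$. We assume that $\Cc$ contains the constant families and is stable under the $\d_i$. If $n=1$, we also assume that integration maps $\Cc$ to $\og$, with kernel $\d\Cc$. Put
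$$\hg=\hg_v\oplus\hg_g=(\Cc\otimes\rr^n)\oplus(\Cc\otimes\kg)\ .$$
This Lie algebra is perfect by (\ref{perf}), and $c$ takes values in $\og\otimes\zg$.

Let $\wg=\bigoplus_{d\ge-1}\wg_d$ be the Lie algebra of polynomial vector fields with rational coefficients, where $\wg_d$ consists of the fields of degree $d+1$. It acts on $\hg$. For $P\in\wg$ define $P_\alpha\in\wg$ by $P(x-y)=\sum_\alpha P_\alpha(x)y^\alpha$, and put $P*X=\sum_\alpha[P_\alpha,x^\alpha X]$. The Leibniz rule gives
\begin{equation}\label{star}
P*X=P(0)\cdot\nabla X-(\mathrm{div}P)(0)X-P'(0)X\ ,
\end{equation}
where the Jacobian matrix $P'$ acts as zero on $\hg_g$. In particular $E*X=-\nu X$, and $P*X=0$ for $P\in\wg_d$ with $d\ge1$.

\begin{lemma}\label{linv}
Let $\om:\hg\times\hg\to Q$ be biadditive and $\wg$-invariant. Then $\om$ vanishes when one argument lies in $\hg_v$, and $\om=0$ if $n\ge2$. If $n=1$ and $\om$ is also invariant under $\hg_v$ and $\kg$, then $\om$ is an additive function of $c$.
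\end{lemma}
{\it Proof:} We work in one of the four summands of $\hg\otimes_\qq\hg$, and write $\equiv$ for equality in the $\wg$-coinvariants. Let $u_i=x_i\otimes1-1\otimes x_i$. Let derivatives, Jacobians and $\nu$ refer to the first factor, and put $L_P=P(u)\cdot\nabla-P'(u)$. Applying $P_\alpha$ to $X\otimes x^\alpha Y$ and summing, we get
\begin{equation}\label{inv}
L_P(X\otimes Y)+X\otimes P*Y\equiv0\ .
\end{equation}
So $L_P\theta\equiv0$ for every tensor $\theta$, when $P$ vanishes to second order. For a quadratic monomial $m$ one checks that
$$\sum_i\big(L_{m\d_i}(u_i\theta)-L_{x_im\d_i}\theta\big)=\nu\,m(u)\theta\ .$$
Hence $u_iu_j\theta\equiv0$. With $P=E$, (\ref{inv}) reads $u\cdot\nabla\theta\equiv\mu\theta$, where $\mu$ is $n$ plus the number of factors equal to $\hg_v$. Replacing $\theta$ by $u_j\theta$ gives $(\mu-1)u_j\theta\equiv0$. If $\mu\ge2$, it follows that $u_j\theta\equiv0$ for all $\theta$, and then $\theta\equiv0$.

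There remains $\hg_g\otimes\hg_g$ for $n=1$, where $\om(\theta)=\om(u\nabla\theta)$. Invariance under $a\d\in\hg_v$, applied to $u^2\theta/2$, gives $\om(u(a\otimes1-1\otimes a)\theta)=0$. Thus $\theta\mapsto\om(u\theta)$ factors through $\hg_g\otimes_\Cc\hg_g=\Cc\otimes\kg\otimes\kg$. By invariance under $\d$ and $\kg$, it factors further through the integral, with values in $\og\otimes(\kg\otimes\kg)_\kg=\og^s$. So $\om$ is an additive function of the Kac--Moody components of $c$. \cqfd

\begin{proposition}\label{plie}
The pairs $([X,Y],c(X,Y))$ generate the abelian group $\hg\oplus(\og\otimes\zg)$. Every biadditive skew two-cocycle $\om:\hg\times\hg\to Q$ has the form
\begin{equation}\label{lam}
\om(X,Y)=\lambda([X,Y],c(X,Y))\ ,\qquad\lambda\ \mbox{additive}.
\end{equation}
\end{proposition}
{\it Proof:} By (\ref{perf}) and the cocycle identity, $\om(Z,X)=0$ if $Z$ vanishes near the support of $X$. Using cut-offs, we may therefore define $\om(Z,X)$ for $Z\in\wg\oplus\kg$, and the cocycle identity persists. Put $\langle P,X\rangle=\sum_\alpha\om(P_\alpha,x^\alpha X)$. The cocycle identity gives
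$$\langle[P,R],X\rangle=\sum_\alpha\om(P_\alpha,R*(x^\alpha X))-\sum_\alpha\om(R_\alpha,P*(x^\alpha X))\ .$$
For $P,R\in\wg$ vanishing at the origin, and $k\in\kg$, we obtain
\begin{align}
\langle[P,R],X\rangle&=\langle P,R*X\rangle-\langle R,P*X\rangle\ ,\label{r1}\\
\langle P,\d_iX\rangle&=\langle\d_i,P*X\rangle\ ,\label{r2}\\
\langle P,[k,X]\rangle&=\om(k,P*X)\ .\label{r3}
\end{align}
Here (\ref{r2}) is the case $R=\d_i$ of the preceding formula, and (\ref{r3}) comes from $[P_\alpha,k]=0$.

Subtract from $\om$ the coboundary $b([X,Y])$, where $b(X)=-\langle E,X/\nu\rangle$. We may then assume $\langle E,\cdot\rangle=0$. Taking $P=E$ in the three identities gives $\langle\d_i,\cdot\rangle=0$, $\om(k,\cdot)=0$, and $\langle R,(d-\nu)X\rangle=0$ for $R\in\wg_d$. Since $\kg=[\kg,\kg]$, (\ref{r3}) now gives $\langle\wg,\hg_g\rangle=0$. Only $\langle\wg_{n+1},\hg_v\rangle$ remains.

Let $n\ge2$. For $R\in\wg_n$ one has $[x_iE,R]=nx_iR-R^iE$, which equals $(n-1)x_ipE$ when $R=pE$. Hence $[\wg_1,\wg_n]$ spans $\wg_{n+1}$, and $\langle\wg_{n+1},\hg_v\rangle=0$ by (\ref{r1}).

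Let $n=1$. By (\ref{r2}), $\langle x^3\d,\xi\d\rangle$ is an additive function of $\int\xi$. For the first component of $c$ the same expression equals $6\int\xi$. After subtracting an additive function of that component, we again have $\langle\wg,\hg\rangle=0$.

By induction on the degree of the polynomial field, $\om(\wg,\hg)=0$. The cocycle identity then says that $\om$ is invariant under $\wg$ and $\kg$. By lemma \ref{linv}, $\om(\hg_v,\hg)=0$. So $\om$ is also $\hg_v$-invariant, and the lemma gives (\ref{lam}).

For the first assertion, recall that $\hg$ is perfect, so we may assume $n=1$. With $P=x^3\d$ cut off, the pairs attached to $(P_\alpha,x^\alpha\xi\d)$ add up to $(0,(6\int\xi,0,\ldots,0))$. The other components of $\og\otimes\zg$ are reached by the commuting pairs $(ak,a'k)$, with $a,a'\in\Cc$ and $k$ in a simple factor. \cqfd

We shall use a graded version. The argument is modelled on the one for current algebras \cite{Ka}.

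\begin{corollary}\label{cgr}
Let $S\ge5$. Let $\om_1,\ldots,\om_{S-1}:\hg\times\hg\to Q$ be biadditive, with $\om_a(X,Y)=-\om_{S-a}(Y,X)$ and
\begin{equation}\label{jac}
\om_{a+b}([X,Y],Z)=\om_a(X,[Y,Z])-\om_b(Y,[X,Z])\qquad(a,b\ge1,\ a+b<S).
\end{equation}
Then the $\om_a$ are all equal, and of the form (\ref{lam}).
\end{corollary}
{\it Proof:} Put $\delta_a=\om_{a+1}-\om_a$. Subtracting two instances of (\ref{jac}) gives
$$\delta_l([X,Y],Z)=\delta_a(X,[Y,Z])\ ,\qquad1\le a<l\le S-2\ .$$
As $\hg$ is perfect, the case $a=1$ gives $\delta_2=\cdots=\delta_{S-2}$, and the case $l=S-2$ gives $\delta_1=\cdots=\delta_{S-3}$. So the $\delta_a$ are one invariant form $\delta$. It is symmetric, because $\delta_a(X,Y)=\delta_{S-a-1}(Y,X)$, and skew by lemma \ref{linv}. Since $\hg$ is divisible, $\delta=0$. Now apply proposition \ref{plie}. \cqfd

\section{Renormalization}\label{sren}

We now replace a small relator in the kernel of $\ch$ by a much smaller one. To apply proposition \ref{psum}, the homology between the two must be given by a single finite identity, valid for all relators. We achieve this by treating all relators at once, as one relator in a group of families.

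Fix $g\ge7$. For small $\kappa>0$, let $I_\kappa$ be the set of triples $(z,\eps,\Lambda)$ such that $0<\eps\le\kappa$ and $1\le\Lambda\le\eps^{-\kappa}$, and $z$ is a relator of genus $g$ supported in $B_1$ with
\begin{equation}\label{hyp}
\ch[z]=0\ ,\quad|z|_q\le\eps^3\ ,\quad\|X-M_\Lambda X\|_q\le\eps^{230}\ \mbox{ for each entry }\e(X)\mbox{ of }z.
\end{equation}
Put $w_r=1+|z|_r$. A {\it family} is a function on some $I_\kappa$, and two families are identified if they agree on a smaller $I_\kappa$. Each family is supported in a fixed compact subset of $\rr^n$. The bounds imposed below must hold on one $I_\kappa$, with constants depending on the family.

Let $\Gc$ be the group of $G$-valued families $f$ for which there are $a>0$ and $C$, independent of $r$, with
\begin{equation}\label{mod}
|f|_q=O(\eps^a)\ ,\qquad|f|_r\le C_r\eps^{-C}w_r\quad\mbox{for all }r.
\end{equation}
Let $\Gc^{(a)}$ be the subgroup defined by a given $a$. Proposition \ref{pcom}, with $\sigma$ a multiple of $\eps^a$, shows that
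\begin{equation}\label{three}
\mbox{each element of $\Gc^{(4a)}$ is a product of three commutators in $\Gc^{(a)}$.}
\end{equation}
In particular $\Gc$ is perfect. The first coordinate $z$ is itself a relator in $\Gc$.

\begin{proposition}\label{pren}
There is a relator $z'$ of genus $7$ in $\Gc^{(7)}$, supported in $B_1$, which has the same class as $z$ in $H_2(\Gc)_D$.
\end{proposition}
{\it Proof:} Let $\widetilde\Gc$ be the quotient of the universal central extension of $\Gc$ whose kernel is $H_2(\Gc)_D$. The group $D$ acts on $\widetilde\Gc$ and fixes the kernel. For $f,f'\in\Gc$, write $\{f,f'\}\in\widetilde\Gc$ for the commutator of any two lifts. The class of $z$ is the central element $\zeta=\prod\{a_i,b_i\}$. Let $\Tc$ be the subgroup generated by the $\{f,f'\}$ with $f,f'\in\Gc^{(28)}$. The main point is that $\zeta\in\Tc$.

i) {\it The low frequency filtration.} Let $\og$ consist of the real families bounded by a constant times a power of $\Lambda$. Let $\Cc$ consist of the families of functions $p$ such that, for all $r$ and $l$,
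$$\|p\|_r\le C_r\Lambda^{C_r}\ ,\qquad\|p\|_{r+l}\le C_{r,l}\,\eps^{-C_l}w_r\ .$$
These algebras satisfy the assumptions of section \ref{slie}. For integers $a\ge1$ put $\Lc_a=\e(\eps^a\hg)$. By (\ref{prod}) and (\ref{tay}), the $\Lc_a$ are subgroups of $\Gc$, with $[\Lc_a,\Lc_b]\subset\Lc_{a+b}$ and $\Lc_a/\Lc_{a+1}=\hg/\eps\hg$. The commutator induces minus the bracket on these quotients. Since $\kappa$ may be decreased, $\Lc_{a+1}\subset\Gc^{(a)}$, and the elements of $\Lc_1$ have bounded $C^{q+1}$-norm. By (\ref{conj}), lifts of $\Lc_1$ therefore normalize $\Tc$.

Let $\Fc^S$ be generated by the $\{f,f'\}$ with $f\in\Lc_a$, $f'\in\Lc_{S-a}$ and $1\le a<S$. It contains $\Fc^{S+1}$ and projects into $\Lc_S$. So lifts of $\Lc_1$ act trivially on $Q=\Fc^S/\Fc^{S+1}$, which is abelian. Put
$$\om_a(X,Y)=\{\e(\eps^aX),\e(\eps^{S-a}Y)\}\in Q\ .$$
The identity $[ff',h]={}^f[f',h]\,[f,h]$ shows that $\om_a$ is biadditive, and that it depends on $X,Y$ only modulo $\eps\hg$. The Hall--Witt identity gives (\ref{jac}). For $S\ge5$, corollary \ref{cgr} shows that $\om_a(X,Y)=\lambda([X,Y],c(X,Y))$ for all $a$. Since $\om_a(X,\eps Y)=0$, the first assertion of proposition \ref{plie} shows that $\lambda$ vanishes on multiples of $\eps$.

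The cocycle $\beta$ defines a central extension of $\Gc$ by $\zg$-valued families. As $\ch$ is $D$-invariant, $\widetilde\Gc$ maps to it. So every element of $\widetilde\Gc$ has a central coordinate. Consider a product of generators $\{\e(\eps^{a_i}X_i),\e(\eps^{S-a_i}Y_i)\}$ of $\Fc^S$. Its image in $\Lc_S/\Lc_{S+1}$ is $-\sum[X_i,Y_i]$. By (\ref{cent}), its central coordinate is $\pm\eps^S\sum c(X_i,Y_i)$ modulo $\eps^{S+1}\og\otimes\zg$. We conclude:
\begin{quote}
$(*)$ Let $S\ge5$. An element of $\Fc^S$ which projects into $\Lc_{S+1}$, and has central coordinate in $\eps^{S+1}\og\otimes\zg$, belongs to $\Fc^{S+1}$.
\end{quote}

ii) {\it Proof that $\zeta\in\Tc$.} By (\ref{three}), every element of $\Gc^{(112)}$ has a lift in $\Tc$. A generator of $\Fc^{226}$ has one entry in $\Lc_{113}\subset\Gc^{(112)}$, and its other entry normalizes $\Tc$. Hence $\Fc^{226}\subset\Tc$.

For an entry $f=\e(X)$ of $z$, put $f^\flat=\e(M_\Lambda X)$. By (\ref{smo}) and (\ref{hyp}), $f^\flat\in\Lc_3$ and $f(f^\flat)^{-1}\in\Gc^{(230)}$. Therefore
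$$\zeta\in\Tc\zeta^\flat\ ,\qquad\zeta^\flat=\prod\{a_i^\flat,b_i^\flat\}\in\Fc^6\ .$$
The element $\zeta$ projects to $1$, and its central coordinate is $\pm\ch[z]=0$. So the central coordinate of $\zeta^\flat$ is $O(\eps^{230})$, by the Lipschitz property of section \ref{schar}. Likewise the projection of $\zeta^\flat$ is $\e(W)$, with $W\in\hg$ and $\|W\|_0=O(\eps^{230})$. Interpolating with $\|W\|_{230r}\le C_r\Lambda^{C_r}$, we get $W\in\eps^{229}\hg$. We may thus apply $(*)$ for $S=6,\ldots,225$. It gives $\zeta^\flat\in\Fc^{226}$, and so $\zeta\in\Tc$.

iii) {\it Reduction of the genus.} Write $\zeta=\prod_{i=1}^N\{u_i,v_i\}$ with $u_i,v_i\in\Gc^{(28)}$, and let $p_i$ be the product of the first $i$ factors. Express each $u_i,v_i$ as a product of commutators. Let $T$ be a translation moving a ball which supports all these elements off itself. If two subgroups of $\Gc$ commute, then $\{\ ,\ \}$ is bimultiplicative on them, so it vanishes when one argument is a product of commutators. Hence lifts of translates of the $u_i,v_i$ by different powers of $T$ commute. Put
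$$u=\prod_{i=1}^N{}^{T^i}u_i\ ,\qquad v=\prod_{i=1}^N{}^{T^i}v_i\ ,\qquad P=\prod_{i=1}^{N-1}{}^{T^i}p_i\ .$$
Then ${}^TP\cdot\{u,v\}=\prod_{i=1}^N{}^{T^i}p_i=P\zeta$, so that $\zeta=P^{-1}\cdot{}^TP\cdot\{u,v\}$. This expression is unchanged when $P$ is multiplied by an element of the kernel. By (\ref{three}) we may therefore replace $P$ by a product of three commutators with entries in $\Gc^{(7)}$. This writes $\zeta$ as a product of seven such commutators. Conjugation by a fixed power of $x\mapsto x/2$ brings their supports into $B_1$. \cqfd

\begin{proposition}\label{ploc}
For each genus $g$ and each ball there are $R$ and $\delta>0$ with the following property. If $z$ is a relator of genus $g$ supported in that ball, with $|z|_R\le\delta$ and $\ch[z]=0$, then $[z]=0$ in $H_2(\BG)$.
\end{proposition}
{\it Proof:} We may assume that the ball is $B_1$ and, adding trivial commutators, that $g\ge7$ and that $z'$ has genus $g$. Proposition \ref{pren} gives a finite identity
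\begin{equation}\label{uni}
z-z'=\d w+\sum_\alpha({}^{h_\alpha}y_\alpha-y_\alpha)\ ,\qquad\d y_\alpha=0\ ,\quad h_\alpha\in D\ ,
\end{equation}
in the bar complex of $\Gc$. Fix $\kappa$ so small that on $I_\kappa$ this identity holds, all its entries are small, and
$$|z'|_q\le\eps^6\ ,\qquad1+|z'|_r\le C_r\eps^{-C}(1+|z|_r)\quad\mbox{for all }r.$$
Then $[z']=[z]$ at every point of $I_\kappa$, and in particular $\ch[z']=0$. Now choose $R$ with $\kappa(R-q)\ge C+232$, and then a small $\eps_0$. Put $\delta=\eps_0^3$, $\eps_{j+1}=\eps_j^2$ and $\Lambda_j=\eps_j^{-\kappa}$. Starting from the given relator $z_0$, define
$$z_{j+1}=z'(z_j,\eps_j,\Lambda_j)\ ,\qquad m_{r,j}=\eps_j^{C+1}(1+|z_j|_r)\ .$$
As long as the recursion is defined, $m_{r,j+1}\le C_r\eps_jm_{r,j}$. For small $\eps_0$ this gives $m_{R,j}\le1$. By (\ref{smo}), each entry $\e(X)$ of $z_j$ then satisfies
$$\|X-M_{\Lambda_j}X\|_q\le C_R\,\eps_j^{\kappa(R-q)-C-1}\le\eps_j^{230}\ .$$
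Also $|z_j|_q\le\eps_j^3$. Hence $(z_j,\eps_j,\Lambda_j)\in I_\kappa$, and the recursion never stops.

For every $r$ the sequence $m_{r,j}$ is bounded in $j$. Let $f$ be one of the finitely many entries of (\ref{uni}), and $f_j$ its value at the $j$-th triple. By (\ref{mod}), $|f_j|_0=O(\eps_j^a)$ and $|f_j|_r=O(\eps_j^{-C'})$, with $C'$ independent of $r$. Interpolation gives $|f_j|_r=O(\eps_j^{a/2})$ for all $r$. As $\eps_j=\eps_0^{2^j}$, the sequence $(f_j)$ belongs to $\Nc$. Thus (\ref{uni}) says that the cycle $(z_j)$ and its shift have the same class in $H_2(\Nc)_D$. By proposition \ref{psum}, $[z_j]=0$ for large $j$. Since $[z_0]=[z_j]$, we are done. \cqfd

\begin{theorem}\label{tmain}
Let $K$ be a compact connected semisimple Lie group with $s\ge0$ simple factors, and $G=C_c^\infty(\rr^n,K)\rtimes\Diff_c(\rr^n)$. Then the characteristic map $\ch:H_2(\BG)\to\zg$ is an isomorphism. That is, $H_2(\BG)=\rr^{1+s}$ for $n=1$, and $H_2(\BG)=0$ for $n\ge2$.
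\end{theorem}
{\it Proof:} We first show that $H_2(\BG)$ is generated by relators of genus $9$, supported in $B'$, whose $C^R$-norm is as small as we like, for any $R\ge q$. Take a small $\sigma$. Represent a class by a bar cycle $\sum\pm(f|f')$, where $f$, $f'$ and $ff'$ are supported in $B_1$ and have $C^R$-norm at most $\sigma^4$. Proposition \ref{pcom} writes $f$ as a word $\gamma_f$ made of three commutators, with entries of $C^R$-norm $O(\sigma)$. In the free group on six letters this word bounds a fixed two-chain. Let $\Delta_f$ be its image. The cycle is the signed sum of the cycles
$$(f|f')-\Delta_f-\Delta_{f'}+\Delta_{ff'}\ .$$
Each of these is the image of a fixed two-cycle of the surface group of genus $9$. Its class is therefore a multiple of the class of the relator $\gamma_f\gamma_{f'}\gamma_{ff'}^{-1}$. For $n\ge2$, proposition \ref{ploc} ends the proof.

Let $n=1$. By proposition \ref{plie} without parameters, there are $Y_i\in\gg$, and $X_i(v)\in\gg$ linear in $v\in\zg$, with $\sum[X_i(v),Y_i]=0$ and $\sum c(X_i(v),Y_i)=v$. Let $|v|\le1$ and $t\to0$. The word $\prod[\e(tX_i(v)),\e(tY_i)]$ is $O(t^3)$ in every norm, and its central coordinate is $\pm t^2v+O(t^3)$. Suppose that a word has the value $\e(t^mZ)$, with $m\ge3$ and $Z$ bounded. Write $Z=\sum[V_i,Z_i]$ by (\ref{perf}), and append $\prod[\e(tV_i),\e(t^{m-1}Z_i)]$. By (\ref{tay}) the new word is $O(t^{m+1})$, and its central coordinate has changed by $O(t^m)$. When we reach $O(t^8)$, we close the word by proposition \ref{pcom}, with $\sigma$ a multiple of $t^2$.

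We obtain relators $z(v,t)$ of fixed genus, supported in a fixed ball, continuous in $v$ and $O(t)$ in every norm, with $\ch[z(v,t)]=\pm t^2v+O(t^3)$. Fix a small $t$. By Brouwer's theorem these values cover a ball $U$ about $0\in\zg$. For $x\in U$, let $\theta(x)$ be the class of one of the relators with value $x$. Proposition \ref{ploc}, applied to concatenations of three relators, gives $\theta(x+y)=\theta(x)+\theta(y)$ whenever $x,y,x+y\in U$. So $\theta$ extends to a homomorphism $\zg\to H_2(\BG)$ with $\ch\circ\theta=\mathrm{id}$. The same proposition gives $[z]=\theta(\ch[z])$ for every small enough relator of genus $9$ supported in $B'$. These generate, so $\theta$ is onto. \cqfd

\section{Foliations and central extensions}\label{sfol}

We pass to global statements by the Mather--Thurston theorem \cite{M1,T2,M3}. For a manifold $M$ of dimension $n$ without boundary, it gives a homology isomorphism from $B\overline{\Diff}_c(M)$ to the space of compactly supported sections of a fibration over $M$ with fibre $\BGa_n$. For $M=\rr^n$ this space is $\Omega^n\BGa_n$. Since $\BGa_n$ is $(n+1)$-connected \cite{T2}, the Hurewicz theorem gives
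$$H_2(B\overline{\Diff}_c(\rr^n))\cong\pi_{n+2}(\BGa_n)\cong H_{n+2}(\BGa_n)\ .$$
For $n=1$, the map $\ch$ corresponds to a non-zero multiple of the Godbillon--Vey class \cite{B,F}.

\begin{corollary}\label{cgv}
The Godbillon--Vey class is an isomorphism $\pi_3(\BGa_1)\to\rr$. Two transversely oriented smooth foliations of codimension one on closed oriented three-manifolds are cobordant as Haefliger structures if and only if they have the same Godbillon--Vey number. The Euler and Godbillon--Vey classes give an isomorphism
$$H_2(\Diff_+(S^1)^\delta)\cong\zz\oplus\rr\ .$$
\end{corollary}
{\it Proof:} The first assertion is theorem \ref{tmain} for $K=1$. The second follows because oriented bordism and homology agree in degree three. Next, $B\overline{\Diff}(S^1)$ has the homology of the free loop space of $\BGa_1$, which is simply connected with $\pi_2=\pi_3(\BGa_1)$. As $\Diff_+(S^1)$ retracts onto the rotations, the Serre spectral sequence gives an exact sequence $0\to\rr\to H_2(\Diff_+(S^1)^\delta)\to\zz\to0$. The last map is the Euler class, and the Godbillon--Vey class splits the first. \cqfd

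\begin{corollary}\label{cht}
Let $n\ge2$.

\noindent i) The space $\BGa_n$ is $(n+2)$-connected. In particular the Haefliger--Thurston conjecture holds in codimension two.

\noindent ii) For every $n$-manifold $M$ without boundary, $H_i(B\Diff_c(M)^\delta)\to H_i(B\Diff_c(M))$ is bijective for $i\le2$ and surjective for $i=3$.

\noindent iii) Every field of three-planes on a closed manifold of dimension $n+3$ is homotopic to the tangent field of a smooth foliation.
\end{corollary}
{\it Proof:} Assertion i) is theorem \ref{tmain} for $K=1$. It implies that the section space over $M$ is $2$-connected. So the first two homology groups of $B\overline{\Diff}_c(M)$ vanish, and ii) follows from the Serre spectral sequence. By \cite{T3}, a plane field of codimension $n\ge2$ is homotopic to a foliation as soon as the classifying map of its normal bundle lifts to $B\Gamma_n$. In dimension $n+3$ the obstructions have coefficients in $\pi_i(\BGa_n)$ with $i\le n+2$, which gives iii). \cqfd

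We finally return to the gauge group. In dimension one, once diffeomorphisms are included, the Schwinger terms account for all central extensions of the abstract group.

\begin{corollary}
Let $K$ be simply connected and $G=C_c^\infty(\rr,K)\rtimes\Diff_c(\rr)$. Then $G$ is perfect, and $\ch$ identifies the kernel $H_2(G^\delta)$ of its universal central extension with $\rr\times(\rr/\zz)^s$.
\end{corollary}
{\it Proof:} The group $G$ has the homotopy type of $\Omega K$. So it is connected and simply connected, with $\pi_2(G)=\zz^s$. By proposition \ref{pcom}, $G$ is perfect and $H_1(\BG)=0$. Hence there is an exact sequence $\pi_2(G)\to H_2(\BG)\to H_2(G^\delta)\to0$. Under $\ch$, the first map is given by the periods of the Kac--Moody forms, and these form a lattice in $0\times\rr^s$ \cite[section 4.4]{PS}. \cqfd

\begin{remark}\textup{
Perfectness of the groups of families $\Nc$ and $\Gc$ was used both to add cycles and to remove their large entries. The same argument in degree three would require control of the second homology of these groups before taking $D$-coinvariants. This is the reason why we stop at $\pi_{n+2}(\BGa_n)$.}
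\end{remark}

\begin{exercise}\textup{
Carry out the construction for contact transformations, replacing $D$ by the translations and dilations of the Heisenberg group.}
\end{exercise}

\end{document}
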